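\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hb}{\overline H}
\newcommand{\fin}{\hfill$\diamondsuit$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Homogenization with defects, interfaces and corners:\\ the case of nonconvex Hamilton--Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the nonlinear advection-diffusion equation $u^\eps-\eps\,a_{ij}(x/\eps)\partial_{ij}u^\eps+H(x/\eps,\nabla u^\eps)=0$, with or without diffusion, in a crystal with defects. Unlike in the linear case, even a local defect survives in the limit. We prove that homogenization holds for coercive Hamiltonians without any convexity, in all dimensions, and for defects of all codimensions: local defects, dislocations, interfaces between incommensurate crystals, and the edges and corners where they meet. The limit is the unique solution of an effective problem defined by correctors attached to cones. The same argument shows that the vanishing viscosity method converges for piecewise continuous Hamiltonians whose discontinuities have corners. The main tool is a comparison principle, obtained by doubling variables in the group of dilations.
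\end{abstract}

\section{Introduction}

This article deals with the limit $\eps\to0$ in the nonlinear advection-diffusion, or Hamilton--Jacobi, equation
\begin{equation}\label{eq:main}
u^\eps-\eps\,a^\eps_{ij}(x/\eps)\,\partial_{ij}u^\eps+H^\eps(x/\eps,\nabla u^\eps)=0\quad\text{in }\RR^d,
\end{equation}
when the coefficients describe a crystal with defects. The basic example is the local defect
\begin{equation}\label{eq:local}
a^\eps=a^{per}+\tilde a,\qquad H^\eps(y,p)=H^{per}(y,p)+\tilde H(y,p)-f(\eps y).
\end{equation}
Here $a^{per}$ and $H^{per}$ are periodic in $y$, the perturbations $\tilde a$ and $\tilde H$ tend to zero as $|y|\to\infty$ (locally uniformly in $p$), and $f$ is bounded and uniformly continuous.

We call \emph{medium} a pair $m=(a,H)$ such that, for every $L$, $H$ is bounded on $\RR^d\times B_L$ and continuous in $p\in B_L$ uniformly in $y$, and
\begin{equation}\label{eq:hyp}
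\left\{\begin{array}{ll}
\text{either (A)}& a\equiv0\text{ and $H$ is continuous,}\\[2pt]
\text{or (B)}& a\in C^{0,\alpha}_{\rm unif}(\RR^d)^{d\times d}\text{ is symmetric and uniformly elliptic,}\\
&\text{and $H$ is measurable in $y$.}
\end{array}\right.
\end{equation}
Solutions are viscosity solutions in case (A). In case (B) they are strong solutions in $W^{2,q}_{\rm loc}$, with $q>d$ fixed. All the media in a given statement are of the same type and share their constants and moduli. To obtain a gradient bound, and for no other purpose, we assume coercivity:
\begin{equation}\label{eq:coer}
\left\{\begin{array}{ll}
\text{(A)}& H(y,p)\to+\infty\text{ as $|p|\to\infty$, uniformly in $y$,}\\[2pt]
\text{(B)}& c|p|^\kappa-C\le H(y,p)\le C(|p|^\kappa+1),\quad\text{with $c>0$ and $\kappa\in\{1,2\}$.}
\end{array}\right.
\end{equation}
We never assume that $H$ is convex.

\medskip

For the linear equation $-a_{ij}\partial_{ij}u+b_j\partial_ju=f$, Blanc, Le Bris and Lions~\cite{BLL} treat sufficiently integrable local defects in dimension $d\ge3$ by constructing an invariant measure. Huang and Ma~\cite{HM} do so in the plane. The defect then modifies the corrector but not the homogenized equation. These works belong to a programme that aims to extend periodic homogenization to imperfect crystals, including those with interfaces~\cite{BLL2}. For~\eqref{eq:main} there is no invariant measure to work with, and the question is more basic. A single defect may change $u^\eps$ at leading order (Remark~\ref{rk:eikonal}), and one must first decide whether there is a limit at all.

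Without defects, periodic and almost periodic homogenization do not require convexity~\cite{LPV,Evans,Ishii,LS05}. With defects, the results we know of are of two kinds. The first concerns first-order equations with a convex or quasi-convex Hamiltonian. Following work of Lions and Souganidis presented at the Coll\`ege de France, Achdou and Le Bris identified the limit for a local defect~\cite{ALB1} and for a defect along a half-line in the plane~\cite{ALB2}; see~\cite{GIM} for dimension one. The limit problems belong to the theory of optimal control on stratified domains~\cite{BH,BC}. The second kind concerns junctions and boundaries with a single normal direction, where comparison principles hold without convexity~\cite{LS16,LS17,FIM}. We know of no earlier convergence theorem for a general nonconvex Hamiltonian with a local defect in dimension $d\ge2$. Likewise, the vanishing viscosity method is known to converge across one interface~\cite{BBCI,LS17}, but we know of no general result at a corner.

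\medskip

Our purpose is to settle both questions, within a class of geometries that we now describe. For two media and an open set $O$, let
$$d_L(m,m';O)=\operatorname*{ess\,sup}_{y\in O}\Bigl(|a-a'|(y)+\sup_{|p|\le L}|H-H'|(y,p)\Bigr).$$
A medium $m$ is \emph{almost periodic along} a linear subspace $T$ if the following holds. For all $L,\delta>0$ there is $R$ such that every ball of radius $R$ in $T$ contains a \emph{$\delta$-period}, that is, a vector $\tau$ with $d_L(m(\tau+\cdot),m;\RR^d)\le\delta$. For $T=\{0\}$ this is no condition.

\begin{definition}\label{def:strat}
The family $m^\eps=(a^\eps,H^\eps)$ is \emph{stratified} if, for each $x\in\RR^d$, there are a linear subspace $T_x$, a medium $m_x$ almost periodic along $T_x$ (the \emph{local model}), and vectors $z^\eps_x\in T_x$, such that
\begin{itemize}
\item[(S1)] $\displaystyle\lim_{r\to0}\limsup_{\eps\to0}\,d_L\bigl(m^\eps(x/\eps+\cdot),\,m_x(z^\eps_x+\cdot);\,B_{r/\eps}\bigr)=0$ for every $L$;
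\item[(S2)] for $x_1$ close to $x$, we have $T_{x_1}=T_x$ if $x_1-x\in T_x$, and $\dim T_{x_1}>\dim T_x$ otherwise.
\end{itemize}
\end{definition}

Here are three examples with $m^\eps=m$ independent of $\eps$. A term $-f(\eps y)$ may be added to each Hamiltonian; it adds $-f(x)$ to the local model at $x$.

\smallskip
\noindent(a) \emph{Local defects}, as in~\eqref{eq:local}. Take $T_0=\{0\}$ and $m_0=m$. For $x\ne0$, take $T_x=\RR^d$, $m_x=m^{per}$ and $z_x^\eps=x/\eps$.

\smallskip
\noindent(b) \emph{Polycrystals.} Let finitely many convex polyhedral cones $C_i$ tile $\RR^d$ face to face. Let the $m_i$ be continuous periodic media with unrelated lattices, and set $m=\sum_i(\rho*\mathbf 1_{C_i})\,m_i$, where $\rho$ is a mollifier. If $x$ is in the relative interior of a face of any dimension, let $T_x$ be the span of that face, $z^\eps_x=x/\eps$, and
$$m_x=\sum_{i\,:\,x\in\overline{C_i}}(\rho*\mathbf 1_{C_i+T_x})\,m_i .$$

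\noindent(c) \emph{Dislocations.} Let $T$ have codimension two, let $\vartheta$ be the polar angle around $T$, and let $e$ be a period of a continuous medium $m^{per}$. Assume that $m$ is almost periodic along $T$ and that $m(y)=m^{per}(y+\vartheta(y)e/2\pi)$ when $\operatorname{dist}(y,T)\ge1$. For $x\in T$, take $T_x=T$, $m_x=m$ and $z^\eps_x=x/\eps$. For $x\notin T$, take $T_x=\RR^d$, $m_x=m^{per}$ and $z_x^\eps=x/\eps+\vartheta(x)e/2\pi$.

\medskip

Our main result, Theorem~\ref{th:main}, states that \emph{for every coercive stratified family, $u^\eps$ converges locally uniformly to the unique solution of an effective problem that depends only on the local models}. The result is qualitative: we do not obtain a rate.

The difficulty is that two limit points of $u^\eps$ come from unrelated sequences of $\eps$, so they cannot be compared at the microscopic level. We show that, if they touch on a defect, a positively homogeneous function fits between their blow-ups. Being scale invariant, this function transmits information from one sequence to the other. With one normal direction, such a function is determined by slopes, as in~\cite{LS16,LS17,FIM}, from which we borrow the simultaneous blow-up of the two functions. In higher codimension there is no such description. We construct the function by applying a dilation whose ratio varies very slowly with the logarithm of the distance to the defect. This step is modelled on the slow rotations used to prove the Mermin--Wagner theorem~\cite{Pfister}.

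\medskip

Section~\ref{sec:central} contains the central comparison principle, Proposition~\ref{prop:central}. In Section~\ref{sec:limit} we establish the bounds on $u^\eps$ and the effective conditions satisfied by its limit points. Section~\ref{sec:homog} gives the homogenization theorem and its consequences.

\section{The central comparison principle}\label{sec:central}

In this section $(m^\eps)$ is stratified, and coercivity is not used. The assumptions are then invariant under $u\to-u$, $H(y,p)\to-H(y,-p)$. Each definition or statement about supersolutions thus has a counterpart for subsolutions, which we use freely. We write $a:D^2=a_{ij}\partial_{ij}$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. We need three notions of solution.

\medskip

\noindent\emph{Microscopic solutions.} A function $W$ on a ball, or on $\RR^d$, is \emph{$L$-regular} if $|\nabla W|\le L$ and, in case (B), the $L^q$ norm of $D^2W$ on every unit ball (intersected with the domain) is at most $L$. It is a \emph{supersolution of level $\mu$} for $m$ if it is $L$-regular for some $L$ and
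$$-a(y):D^2W+H(y,\nabla W)\ge\mu .$$

\noindent\emph{Limit solutions.} A function $v$ is a \emph{limit supersolution of level $\mu$} for $(m^\eps)$ in an open set $O$ if there is $L$ with the following property. For every ball $B\Subset O$ and every $\eta>0$, there are $\eps<\eta$ and an $L$-regular supersolution $W$ of level $\mu-\eta$ for $m^\eps$ in $B/\eps$ such that
$$|\eps W(x/\eps)-v(x)|\le\eta\quad\text{on }B.$$
Only some sequence of values of $\eps$ is involved, and it may depend on $v$. A single medium is regarded as a constant family.

\medskip

\noindent\emph{Effective solutions.} A \emph{cone at $x$} is a Lipschitz function $\phi$ on $\RR^d$, positively homogeneous of degree one, such that $\phi(y+\tau)=\phi(y)+\phi(\tau)$ for all $y\in\RR^d$ and $\tau\in T_x$. Its effective Hamiltonians are
\begin{equation}\label{eq:Hbar}
\begin{aligned}
\Hb^-(x,\phi)&=\sup\{\mu:\ m_x\text{ has a supersolution $W\ge\phi$ of level $\mu$ in }\RR^d\},\\
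\Hb^+(x,\phi)&=\inf\{\lambda:\ m_x\text{ has a subsolution $W\le\phi$ of level $\lambda$ in }\RR^d\}.
\end{aligned}
\end{equation}
The functions $W$ play the role of correctors. A \emph{blow-up} of a Lipschitz function $u$ at $x$ is a locally uniform limit of $(u(x+r_k\,\cdot)-u(x))/r_k$ with $r_k\to0$. We say that $u$ is an \emph{effective subsolution of level $\lambda$} in $O$ if $\Hb^-(x,\phi)\le\lambda$ whenever $x\in O$ and the cone $\phi$ lies above some blow-up of $u$ at $x$. It is an \emph{effective supersolution of level $\mu$} if $\Hb^+(x,\phi)\ge\mu$ whenever $\phi$ lies below some blow-up.

\begin{proposition}\label{prop:central}
Let $\lambda<\mu$. In a neighborhood of $x_0$, let $u$ be an effective subsolution of level $\lambda$, and let $v$ be a limit supersolution of level $\mu$. Then $u-v$ does not have a local maximum at $x_0$. The same holds if $u$ is a limit subsolution and $v$ an effective supersolution.
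\end{proposition}

We first collect some elementary facts. Below, $\omega$ denotes various moduli, which tend to zero at $0$ and depend only on $L$ and on the constants of the media. Each operation may replace $L$ by a larger constant that depends only on these.

\begin{lemma}\label{lem:micro}
Let $W$ be an $L$-regular supersolution of level $\mu$ for $m$ in a ball $B$.
\begin{itemize}
\item[(i)] If $U$ is a subsolution of level $\lambda<\mu$, then $U-W$ has no local maximum in $B$.
\item[(ii)] If $\psi\in C^2$ and $|\nabla\psi|+|D^2\psi|\le\eta\le1$, then $W+\psi$ is a supersolution of level $\mu-\omega(\eta)$.
\item[(iii)] If $d_L(m,m';B)\le\delta\le1$, then $m'$ has a supersolution $W'$ of level $\mu-\omega(\delta)$ in $B$ with $|W'-W|\le\omega(\delta)$. Here $\omega$ does not depend on $B$.
\item[(iv)] A locally uniform limit of $L$-regular supersolutions of level $\mu$ for $m$ is again one.
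\end{itemize}
\end{lemma}

\noindent{\bf Proof.} Assertion (ii) is immediate. In case (A), (i) and (iv) are the usual comparison and stability properties of Lipschitz viscosity solutions, and (iii) holds with $W'=W$.

In case (B), the continuous gradients of $U$ and $W$ agree at a local maximum of $U-W$. Hence $a:D^2(U-W)\ge(\mu-\lambda)/2$ almost everywhere nearby, which contradicts Bony's maximum principle~\cite{Bony}. In (iv), the gradients converge locally uniformly and the Hessians weakly in $L^q_{\rm loc}$. For (iii), solve
$$K\psi-a':D^2\psi=\mathbf 1_B\,|(a'-a):D^2W|\quad\text{in }\RR^d,$$
with $K$ a large constant. Apply the $W^{2,q}(\RR^d)$ estimate for $K-a':D^2$ (see~\cite{Krylov}) to $e^{-\langle y-y_0\rangle}\psi$; the commutator terms are absorbed because $K$ is large. It gives $\|\psi\|_{W^{2,q}(B_1(y_0))}\le CL\delta$ for every $y_0$. Thus $|\psi|+|\nabla\psi|\le CL\delta$. Since $-a':D^2(W+\psi)\ge-a:D^2W-K\psi$ in $B$, we may take $W'=W+\psi$.\fin

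\begin{lemma}\label{lem:limit}
Limit supersolutions have the following properties.
\begin{itemize}
\item[(i)] Adding $\psi\in C^2$ with $|\nabla\psi|\le\eta\le1$ lowers the level by at most $\omega(\eta)$.
\item[(ii)] They are stable under locally uniform limits, with convergent levels and a common constant $L$.
\item[(iii)] Let $m$ be almost periodic along $T$, and let $z^\eps\in T$. Then $m$ and the family $m(z^\eps+\cdot)$ have the same limit supersolutions. These are invariant under translations along $T$ and under the dilations $v\mapsto v(r\,\cdot)/r$.
\item[(iv)] Let $x\in\RR^d$ and $O\subset B_r(x)$. If $v$ is a limit supersolution for $(m^\eps)$ in $O$, then $v(x+\cdot)$ is one for $m_x$, and conversely. The loss in level tends to zero with $r$, for fixed $x$ and $L$.
\end{itemize}
In particular, a blow-up at $x$ of a limit supersolution of level $\mu$ for $(m^\eps)$ is a limit supersolution of level $\mu$ for $m_x$ in $\RR^d$.
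\end{lemma}

\noindent{\bf Proof.} For (i), apply Lemma~\ref{lem:micro}(ii) to $\eps^{-1}\psi(\eps y)$, whose Hessian is $O(\eps)$. Assertion (ii) follows from the definition.

For (iii), fix $\delta$ and write $z^\eps=\tau^\eps+h^\eps$, where $\tau^\eps$ is a $\delta$-period and $h^\eps$ is bounded. Translate $W$ by $\pm h^\eps$ and apply Lemma~\ref{lem:micro}(iii). This changes $\eps W(x/\eps)$ by $O(\eps)$ and the level by $\omega(\delta)$, and $\delta$ is arbitrary. The choice $z^\eps=z/\eps$ gives translation invariance. A dilation amounts to replacing $\eps$ by $\eps/r$.

Assertion (iv) follows from (S1), Lemma~\ref{lem:micro}(iii) and (iii). The last statement combines (ii), (iii) and (iv).\fin

\noindent{\bf Proof of Proposition~\ref{prop:central}.}
By symmetry we prove only the first statement. We argue by descending induction on $\dim T_{x_0}$. Set $T=T_{x_0}$, and denote by $x^\top$ and $x^\perp$ the components of $x$ along $T$ and orthogonal to $T$. By (S2), we may assume that the statement holds at all points near $x_0$ that are not in $x_0+T$. There are no such points if $T=\RR^d$.

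Suppose that $u-v$ has a local maximum at $x_0$. We add $|x-x_0|^2$ to $v$, so that the maximum is strict, and fix $\mu_1\in(\lambda,\mu)$. By Lemma~\ref{lem:limit}(i), (iii) and (iv), we can choose $r$ so small that
\begin{itemize}
\item $x_0$ is the only maximum point of $u-v$ in $\overline B_r(x_0)$, and (S2) holds in this ball;
\item for all $\tau\in T$ with $|\tau|\le r$, $v(\cdot+\tau)$ is a limit supersolution of level $\mu_1$ for $(m^\eps)$ in $B_r(x_0)$.
\end{itemize}

\noindent{\it Step 1: blow-up at a point of the defect.} Let $(x_1,\tau_1)$ maximize
$$u(x)-v(x+\tau)-\frac{|\tau|^2}{2\gamma}\qquad\text{over }x\in\overline B_r(x_0),\ \tau\in T\cap\overline B_r .$$
As $\gamma\to0$, this pair tends to $(x_0,0)$. We fix $\gamma$ so that it is an interior point. The induction hypothesis, applied to $u$ and $v(\cdot+\tau_1)$, gives $x_1\in x_0+T$. Hence $T_{x_1}=T$. From now on, $m$ denotes the local model $m_{x_1}$.

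Let $U$ and $V$ be blow-ups of $u$ and $v(\cdot+\tau_1)$ at $x_1$, along the same sequence $r_k$. Then $V$ is a limit supersolution of level $\mu_1$ for $m$ in $\RR^d$. With $p=-\tau_1/\gamma$, maximality yields
\begin{equation}\label{eq:twin}
U(x)+p\cdot\tau\le V(x+\tau)\quad(x\in\RR^d,\ \tau\in T),\qquad U(0)=V(0)=0 .
\end{equation}

\noindent{\it Step 2: removing the tangential variables.} Let $\mathcal S$ be the class of Lipschitz functions $Z$ on $\RR^d$ with the following property: $Z-Y$ has no local maximum at $x$ whenever $x\notin T$ and $Y$ is a limit supersolution for $m$ near $x$, of level greater than $\lambda$.

By Lemma~\ref{lem:limit}(iii), $\mathcal S$ is invariant under the addition of constants, translations along $T$, and the dilations
$$Z_t(x)=e^{-t}Z(e^tx),\qquad t\in\RR .$$
It is also stable under locally uniform limits and finite-valued suprema of equi-Lipschitz families. Indeed, a local maximum of $Z-Y$ at $x$ is made strict by adding $|\cdot-x|^2$ to $Y$, at an arbitrarily small cost in level near $x$. It then produces a nearby local maximum for an approximating function, or for a member of the family that nearly attains the supremum at $x$.

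We have $U\in\mathcal S$. Otherwise, the same perturbation gives a limit supersolution $Y$ for $m$, of level greater than $\lambda$, and points $\xi_k\to x\notin T$ such that
$$u-r_kY\bigl((\cdot-x_1)/r_k\bigr)\quad\text{has a local maximum at }x_1+r_k\xi_k\notin x_0+T .$$
For large $k$, the subtracted function is a limit supersolution for $(m^\eps)$ of level greater than $\lambda$, by Lemma~\ref{lem:limit}(iii) and (iv). This contradicts the induction hypothesis.

Now set $U^*(x)=\sup_{\tau\in T}\{U(x-\tau)+p\cdot\tau\}$. By~\eqref{eq:twin},
\begin{equation}\label{eq:Ustar}
U^*\in\mathcal S,\qquad U\le U^*\le V,\qquad U^*(0)=0,\qquad U^*(x+\tau)=U^*(x)+p\cdot\tau\quad(\tau\in T).
\end{equation}

\noindent{\it Step 3: slow dilations.} This is the main step. Fix $s\in\RR$. We claim that, for every small $\eta>0$, there is $r_0>0$ such that
\begin{equation}\label{eq:claim}
U^*_s(x)\le V(x)+\eta|x|\qquad\text{whenever }|x^\perp|\le r_0 .
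\end{equation}
Let $\Lambda>0$ be a Lipschitz constant of $U^*$. By~\eqref{eq:Ustar}, $U^*_t(x)=p\cdot x+e^{-t}U^*(e^tx^\perp)$. Therefore
\begin{equation}\label{eq:lipt}
|U^*_t(x)-U^*_{t'}(x)|\le2\Lambda\,|x^\perp|\,\min(1,|t-t'|).
\end{equation}
Since $\int_0^1d\rho/\rho=\infty$, there are $r_0>0$ and a smooth function $\theta$ on $[0,1]$ with
$$\theta=s\ \text{ on }[0,r_0],\qquad\theta(1)=0,\qquad|\rho\,\theta'(\rho)|\le\frac{\eta}{4\Lambda}.$$
Put $M=4\Lambda^2/\eta$. For $|x^\perp|\le1$ and $t\in\RR$, consider
$$\Xi(x,t)=U^*_t(x)-V(x)-\eta|x|-M\,|x^\perp|\,\bigl(t-\theta(|x^\perp|)\bigr)^2 .$$
It suffices to prove that $\Xi\le0$, since \eqref{eq:claim} then follows by taking $t=s$.

Suppose that $\sup\Xi>0$. By~\eqref{eq:Ustar} and~\eqref{eq:lipt},
$$U^*_t(x)-V(x)\le2\Lambda|x^\perp|\min(1,|t|).$$
On the set where $\Xi\ge\frac12\sup\Xi$, it follows that $|x^\perp|$ is bounded away from zero, $|x|\le2\Lambda/\eta$, and $M(t-\theta)^2\le2\Lambda$. So the supremum is attained at some $(\bar x,\bar t)$ with $\bar x\notin T$. When $|x^\perp|=1$,
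$$\Xi(x,t)\le2\Lambda|t|-Mt^2-\eta\le\Lambda^2/M-\eta<0 .$$
Hence $0<|\bar x^\perp|<1$.

Let $h=\bar t-\theta(|\bar x^\perp|)$. Comparing $\Xi(\bar x,\bar t)$ with $\Xi(\bar x,\bar t-h)$ and using~\eqref{eq:lipt}, we get $Mh^2\le2\Lambda|h|$, that is, $|h|\le2\Lambda/M$. The function
$$\psi(x)=\eta|x|+M|x^\perp|\bigl(\bar t-\theta(|x^\perp|)\bigr)^2$$
is smooth near $\bar x$, and
$$|\nabla\psi(\bar x)|\le\eta+Mh^2+2M|h|\,\frac{\eta}{4\Lambda}\le3\eta .$$
By Lemma~\ref{lem:limit}(i), $V+\psi$ is a limit supersolution near $\bar x$, of level $\mu_1-\omega(4\eta)$. This level exceeds $\lambda$ when $\eta$ is small. But $U^*_{\bar t}-(V+\psi)$ has a local maximum at $\bar x\notin T$, and $U^*_{\bar t}\in\mathcal S$. This contradiction proves~\eqref{eq:claim}.

We now blow up again at the origin. Choose $t_k\to-\infty$ such that $U_{t_k}$, $U^*_{t_k}$ and $V_{t_k}$ converge locally uniformly, to $\widehat U$, $\widehat U^*$ and $\widehat V$. Dilating~\eqref{eq:claim}, letting $k\to\infty$ and then $\eta\to0$, we find that $\widehat U^*_s\le\widehat V$ in $\RR^d$ for \emph{every} $s$. Consequently
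$$\phi=\sup_{s\in\RR}\widehat U^*_s$$
is finite, Lipschitz and positively homogeneous, and satisfies $\phi(x+\tau)=\phi(x)+p\cdot\tau$ for $\tau\in T$. So $\phi$ is a cone at $x_1$, and
\begin{equation}\label{eq:cone}
\phi\in\mathcal S,\qquad\widehat U\le\phi\le\widehat V,\qquad\widehat V(0)=0 .
\end{equation}
Moreover $\widehat V$ is a limit supersolution of level $\mu_1$ for $m$ in $\RR^d$. By a diagonal argument, $\widehat U$ is a blow-up of $u$ at $x_1$. Since $u$ is an effective subsolution,
\begin{equation}\label{eq:low}
\Hb^-(x_1,\phi)\le\lambda .
\end{equation}

\noindent{\it Step 4: construction of a corrector.} We contradict~\eqref{eq:low}. By the definition of limit supersolutions, there are $R_k\to\infty$ and uniformly regular supersolutions $W_k$ for $m$ in $B_{2R_k}$, of level $\mu_1-o(1)$, such that $W_k-R_k\widehat V(\cdot/R_k)=o(R_k)$ uniformly. By~\eqref{eq:cone} and the homogeneity of $\phi$,
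$$W_k\ge\phi-o(R_k),\qquad W_k(0)=o(R_k).$$
Fix $\mu_2\in(\lambda,\mu_1)$. Then fix $\eta>0$ so small that $Z_k=W_k+\eta\langle y\rangle$ is a supersolution of level $\mu_2$ for large $k$. Let $y_k$ minimize $Z_k-\phi$ on $\overline B_{R_k}$. Comparison with the value at the origin gives $\eta|y_k|=o(R_k)$.

We claim that $\rho_k=|y_k^\perp|$ is bounded. Otherwise, along a subsequence, $\rho_k\to\infty$ and $y_k^\perp/\rho_k\to\xi\notin T$, while $\rho_k=o(R_k)$. After a further extraction, the functions
$$x\longmapsto\rho_k^{-1}\bigl(Z_k(y_k^\top+\rho_kx)-Z_k(y_k^\top)\bigr)$$
converge locally uniformly in $\RR^d$ to some $Y$. By Lemma~\ref{lem:limit}(iii), applied with $\eps=1/\rho_k$ and $z^\eps=y_k^\top$, $Y$ is a limit supersolution of level $\mu_2$ for $m$. Since $\phi(y_k^\top+\rho_kx)=\phi(y_k^\top)+\rho_k\phi(x)$, the function $\phi-Y$ has a maximum at $\xi$. This is impossible, because $\phi\in\mathcal S$.

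Now fix $\delta>0$. Since $\rho_k$ is bounded, there are $\delta$-periods $\tau_k\in T$ with $|\tau_k-y_k|$ bounded. The Lipschitz bounds and the minimality of $y_k$ give $Z_k-\phi\ge(Z_k-\phi)(\tau_k)-C$ on $B_{R_k}$, with $C$ independent of $k$. Hence
$$Z_k(\tau_k+y)-Z_k(\tau_k)\ge\phi(y)-C\qquad\text{for }|y|\le R_k/2 .$$
The left-hand side vanishes at $y=0$ and is a supersolution of level $\mu_2$ for $m(\tau_k+\cdot)$. We apply Lemma~\ref{lem:micro}(iii), pass to a limit by Lemma~\ref{lem:micro}(iv), and add a constant. This gives a supersolution $W\ge\phi$ for $m$ in $\RR^d$, of level $\mu_2-\omega(\delta)$. Since $\delta$ is arbitrary, $\Hb^-(x_1,\phi)\ge\mu_2>\lambda$. This contradicts~\eqref{eq:low} and ends the proof.\fin

\begin{remark}[On the locality of the argument]\label{rk:local}\rm
Definition~\ref{def:strat} was used only near $x_0$. The equation entered only through Lemma~\ref{lem:micro}. When $T_{x_0}=\{0\}$, no almost periodicity is needed at $x_0$: all we used about the surrounding medium is that the comparison holds in a punctured neighborhood of $x_0$.
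\end{remark}

\section{Passage to the limit}\label{sec:limit}

We first show that limits satisfy the effective conditions. The argument is a version of the perturbed test function method of Evans~\cite{Evans}.

\begin{proposition}\label{prop:consist}
For a stratified family, a limit subsolution of level $\lambda$ is an effective subsolution of level $\lambda$. The same holds for supersolutions.
\end{proposition}

\noindent{\bf Proof.} Let $U$ be a blow-up of the limit subsolution at $x$, and let $\phi\ge U$ be a cone. Let $W\ge\phi$ be a supersolution of level $\mu$ for $m_x$ in $\RR^d$. We must show that $\mu\le\lambda$.

By Lemma~\ref{lem:limit}, $U$ is a limit subsolution of level $\lambda$ for $m_x$. So there are $R_k\to\infty$ and uniformly regular subsolutions $U_k$ in $B_{2R_k}$, of level $\lambda+o(1)$, with $U_k\le\phi+o(R_k)$ and $U_k(0)=o(R_k)$. Fix a small $\eta>0$. The function $U_k-\eta\langle y\rangle-W$ is $o(R_k)$ at the origin and at most $-\eta R_k+o(R_k)$ on $\partial B_{R_k}$. For large $k$ it therefore has an interior maximum. Lemma~\ref{lem:micro}(i) and (ii) give $\mu\le\lambda+\omega(\eta)+o(1)$. We let $k\to\infty$ and then $\eta\to0$.\fin

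Under~\eqref{eq:coer}, the existence of a unique bounded solution of~\eqref{eq:main} is classical. The following bounds are also essentially known. We include a proof because $H$ may be discontinuous in case (B).

\begin{proposition}\label{prop:bounds}
Assume~\eqref{eq:hyp} and~\eqref{eq:coer}. Then the bounded solutions $u^\eps$ of~\eqref{eq:main} are uniformly bounded, and the functions $W^\eps(y)=\eps^{-1}u^\eps(\eps y)$ are $L$-regular, with $L$ independent of $\eps$.
\end{proposition}

\noindent{\bf Proof.} The maximum principle, applied to $\pm u^\eps-\eta\langle x\rangle$, gives $|u^\eps|\le\sup|H^\eps(\cdot,0)|$. Dropping the superscripts, we thus have
$$|-a:D^2W+H(y,\nabla W)|\le C_0 .$$
In case (A), coercivity bounds $\nabla W$.

In case (B), choose $K$ and then $R$ so large that $K|y-y_0|$ is a supersolution of level $C_0+1$ outside $B_R(y_0)$. Since $W$ is bounded, $W-K|y-y_0|$ attains its maximum. By Bony's principle it does so in $\overline B_R(y_0)$. Hence
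$$W(y)\le\max_{\overline B_R(y_0)}W+K|y-y_0|\qquad\text{for all }y .$$
The function $N=\max_{\overline B_{4R}(y_0)}W-W$ is therefore nonnegative in $B_{4R}(y_0)$, has minimum at most $4KR$ on $\overline B_R(y_0)$, and satisfies
$$c|\nabla N|^\kappa-C\le-a:D^2N\le C(|\nabla N|^\kappa+1).$$
If $\kappa=1$, the weak Harnack inequality~\cite[Theorem 9.22]{GT} bounds $N$ in $L^s(B_{2R}(y_0))$ for some $s>0$. The local maximum principle~\cite[Theorem 9.20]{GT} then bounds $N$ on $B_R(y_0)$. If $\kappa=2$, the function $E=e^{\gamma N}$ satisfies $-a:D^2E\ge-C\gamma E$ for small $\gamma$, and $-a:D^2E\le C\gamma E$ for large $\gamma$. We apply the first theorem with a small $\gamma$, and the second, which allows any exponent $s>0$, with a large $\gamma$.

In both cases, the oscillation of $W$ on $B_R(y_0)$ is bounded independently of $y_0$ and $\eps$. Finally, when $a$ is uniformly elliptic and uniformly continuous, the inequality $|a:D^2W|\le C(1+|\nabla W|^2)$ implies interior $W^{2,q}$ bounds in terms of the oscillation~\cite{LU}.\fin

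\begin{remark}[Away from the defects]\label{rk:periodic}\rm
Suppose that $T_x=\RR^d$ and that $m_x$ is periodic and coercive. The cones are then the linear functions $\phi(y)=p\cdot y$, and $\Hb^\pm(x,\phi)$ both equal the classical effective Hamiltonian $\Hb(p)$. Indeed, the periodic corrector gives $\Hb^+\le\Hb(p)\le\Hb^-$. Conversely, if $W^+\le\phi\le W^-$ are admissible in~\eqref{eq:Hbar}, then $W^+-W^--\eta\langle y\rangle$ has a maximum, so that $\Hb^-\le\Hb^+$ by Lemma~\ref{lem:micro}. Since viscosity inequalities pass to blow-ups, effective sub- and supersolutions in such a region are the usual viscosity ones.
\end{remark}

\section{Application to homogenization}\label{sec:homog}

\begin{theorem}\label{th:main}
Let $(m^\eps)$ be a stratified family, and let $u^\eps$ be bounded solutions of~\eqref{eq:main}. Assume~\eqref{eq:coer} or, more generally, that the conclusion of Proposition~\ref{prop:bounds} holds. Then $u^\eps$ converges locally uniformly in $\RR^d$ as $\eps\to0$. Its limit is the unique bounded Lipschitz function $u$ such that, for every $x\in\RR^d$ and every cone $\phi$ at $x$,
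\begin{align}
u(x)+\Hb^-(x,\phi)&\le0\quad\text{if $\phi$ lies above some blow-up of $u$ at $x$,}\label{eq:sub}\\
u(x)+\Hb^+(x,\phi)&\ge0\quad\text{if $\phi$ lies below some blow-up of $u$ at $x$.}\label{eq:super}
\end{align}
Moreover, every bounded Lipschitz function satisfying~\eqref{eq:sub} lies below every bounded Lipschitz function satisfying~\eqref{eq:super}.
\end{theorem}

\noindent{\bf Proof.} By Ascoli's theorem, $u^\eps$ has limit points. Let $v$ be one of them. For every $x_0$ and $\gamma>0$, $v$ is a limit subsolution of level $-v(x_0)+\gamma$ and a limit supersolution of level $-v(x_0)-\gamma$ near $x_0$. By Proposition~\ref{prop:consist}, $v$ satisfies~\eqref{eq:sub} and~\eqref{eq:super}.

Let $w$ be a bounded Lipschitz function satisfying~\eqref{eq:sub}. For $\eta\in(0,1)$, let $x_0$ maximize $w-v-\eta\langle x\rangle$. Near $x_0$, $w$ is an effective subsolution of level $-w(x_0)+\gamma$, and $v+\eta\langle x\rangle$ is a limit supersolution of level $-v(x_0)-\gamma-\omega(\eta)$. Proposition~\ref{prop:central} forces $w(x_0)-v(x_0)\le\omega(\eta)+2\gamma$. As $\gamma$ is arbitrary,
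$$w(x)-v(x)\le\omega(\eta)+\eta\langle x\rangle\qquad\text{for all }x .$$
Letting $\eta\to0$, we obtain $w\le v$. By symmetry, every bounded Lipschitz function satisfying~\eqref{eq:super} lies above $v$. This proves the comparison and the uniqueness. All limit points therefore coincide.\fin

The theorem applies to examples (a), (b) and (c). In view of Remark~\ref{rk:periodic}, the first one reads as follows.

\begin{corollary}\label{cor:local}
Assume~\eqref{eq:local}, \eqref{eq:hyp} and~\eqref{eq:coer}. Then $u^\eps$ converges locally uniformly to the unique bounded Lipschitz viscosity solution of
$$u+\Hb^{per}(\nabla u)=f\quad\text{in }\RR^d\setminus\{0\}$$
that satisfies~\eqref{eq:sub} and~\eqref{eq:super} at the origin. There, the cones are all the positively homogeneous Lipschitz functions, and the local model is $(a^{per}+\tilde a,\ H^{per}+\tilde H-f(0))$.
\end{corollary}

\begin{remark}[The defect is seen in the limit]\label{rk:eikonal}\rm
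Take $a=0$, $f=0$ and $H=|p|-\ell(y)$, where $\ell=1$ outside a ball and $\ell(y_0)=\min\ell<1$. For large $K$, the function $K|y-y_0|+K|y_0|$ is a supersolution of level $-\ell(y_0)$, and it lies above any given cone. Hence $u(0)\le\ell(y_0)$, whereas $u\equiv1$ without the defect. This is the condition at the origin found in~\cite{ALB1}.
\end{remark}

We next turn to the vanishing viscosity method. We say that $H(x,p)$ is \emph{piecewise continuous} if each point has a neighborhood and a smooth chart with the following property. The chart sends the point to the origin, and there is a face-to-face tiling of $\RR^d$ by finitely many convex polyhedral cones such that, in the interior of each cone, $H$ is the restriction of a continuous function of $(x,p)$. This covers chessboards, triple junctions and curved interfaces.

\begin{corollary}\label{cor:vv}
Let $H$ be piecewise continuous, and let $(\mathrm{Id},H)$ be a medium satisfying~\eqref{eq:coer}. Then the bounded solutions of
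$$u^\eps-\eps\Delta u^\eps+H(x,\nabla u^\eps)=0\quad\text{in }\RR^d$$
converge locally uniformly as $\eps\to0$.
\end{corollary}

\noindent{\bf Proof.} The equation is~\eqref{eq:main} with $H^\eps(y,p)=H(\eps y,p)$, so Proposition~\ref{prop:bounds} applies. Let $u$ and $v$ be two limit points, and let $x_0$ maximize $u-v-\eta\langle x\rangle$. In the chart $\xi=\Psi(x)$ at $x_0$, the equation has the same form, with diffusion matrix $D\Psi\,D\Psi^T$ and Hamiltonian
$$H(x,D\Psi^Tp)-\eps\,\Delta\Psi\cdot p .$$
We extend these coefficients outside the chart so that~\eqref{eq:hyp} holds. Limit sub- and supersolutions keep their levels under this change of variables.

The new family is stratified near $\xi=0$. Indeed, $T_\xi$ is the span of the face that contains $\xi$ in its relative interior. The local model is obtained by freezing at $\xi$ the matrix and each continuous piece of the Hamiltonian, and it is invariant along $T_\xi$. Propositions~\ref{prop:central} and~\ref{prop:consist} are local, and they give $u(x_0)-v(x_0)\le\omega(\eta)$ as before. Hence $u\le v$, and $u=v$ by symmetry.\fin

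The time-dependent problem follows. Write $\mathcal A^\eps w=-\eps\,a^\eps(x/\eps):D^2w+H^\eps(x/\eps,\nabla w)$. This operator is accretive for the uniform norm, by the maximum principle. Its resolvents are defined on bounded uniformly continuous functions. It thus generates a contraction semigroup~\cite{CL}, which gives the viscosity solution of the Cauchy problem when $H^\eps$ is continuous.

\begin{corollary}\label{cor:time}
Let $(m^\eps)$ be stratified and satisfy~\eqref{eq:coer}, and let $g$ be bounded and uniformly continuous. Then the solutions of $\partial_tU^\eps+\mathcal A^\eps U^\eps=0$, $U^\eps(0)=g$, converge locally uniformly in $[0,\infty)\times\RR^d$.
\end{corollary}

\noindent{\bf Proof.} By contraction we may assume that $g\in C^2_b$. Then $\|\mathcal A^\eps g\|_\infty\le C$ for $\eps\le1$. By~\cite{CL}, $U^\eps$ is $C$-Lipschitz in time, and
$$\bigl\|U^\eps(t)-(I+\tfrac tn\mathcal A^\eps)^{-n}g\bigr\|_\infty\le2Ct\,n^{-1/2}.$$
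It suffices to prove that each iterate of the resolvent converges. Suppose that the functions $g^\eps$ are uniformly bounded, equi-Lipschitz and locally uniformly convergent. For $h>0$, the family $(h\,a^\eps,\ hH^\eps-g^\eps(\eps\,\cdot))$ is then stratified and coercive. By Proposition~\ref{prop:bounds} and Theorem~\ref{th:main}, the functions $(I+h\mathcal A^\eps)^{-1}g^\eps$ have the same three properties. We conclude by induction.\fin

\begin{remark}[Back to the linear equation]\rm
Let $(a,b)$ be as in one of the examples (a)--(c), with $a$ uniformly elliptic. Let $w^\eps$ solve
$$\partial_tw^\eps-\eps\,a_{ij}(x/\eps)\partial_{ij}w^\eps+b_j(x/\eps)\partial_jw^\eps=0,\qquad w^\eps(0)=e^{-g/\eps}.$$
Then $-\eps\log w^\eps$ solves the Cauchy problem with $H=a\,p\cdot p+b\cdot p$, and it converges by Corollary~\ref{cor:time}. This gives the exponential asymptotics for the operator of~\cite{BLL}, with no integrability condition on the defect and no centering condition on the drift.
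\end{remark}

\begin{remark}[On polycrystals with several vertices]\rm
Consider finitely many convex polyhedral grains meeting face to face. Fill them with continuous coercive periodic media $m_i(x/\eps)$, joined as in (b). Choose a point $x_\Sigma$ on each face $\Sigma$, of any dimension. The phases of $x_\Sigma/\eps$ modulo the lattices now vary with $\eps$, and so do the local models.

Nevertheless, $u^\eps$ converges along every sequence for which these phases converge, and the limit depends only on the limiting phases. Indeed, take two limit points with the same limiting phases. Near a point in the relative interior of $\Sigma$, and after translation by $x_\Sigma$, both are limit sub- and supersolutions for one and the same medium of type (b), by Lemma~\ref{lem:micro}(iii). Propositions~\ref{prop:central} and~\ref{prop:consist} apply to that medium, and we conclude as in Theorem~\ref{th:main}.
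\end{remark}

\begin{remark}[On the gradient bound]\rm
The gradient bound cannot be dropped, even for a linear equation. Identify $\RR^2$ with $\mathbb C$, and take $a=0$ and
$$H^\eps(y,p)=-b(y)\cdot p-f(\eps y),\qquad b(y)=(1+i)\frac{y-1}{\langle y-1\rangle}.$$
This family is stratified. Let $Y$ be the trajectory of $b$ issued from the origin. It is a logarithmic spiral, and $\eps Y(t/\eps)=-t\,e^{i\log(t/\eps)}+O(\eps)$ for fixed $t>0$. Hence
$$u^\eps(0)=\int_0^\infty e^{-t}f\bigl(\eps Y(t/\eps)\bigr)\,dt=\int_0^\infty e^{-t}f\bigl(-t\,e^{i\log(t/\eps)}\bigr)\,dt+o(1).$$
If $f$ is a nonnegative bump supported near the point $1$, the last integral is a nonconstant periodic function of $\log\eps$, so $u^\eps$ does not converge. Step~3 shows that a Lipschitz bound excludes this memory of the microscopic scale.
\end{remark}

\end{document}
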